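\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dee}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The boundary of Teichm\"uller space is nowhere convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Teichm\"uller space of complex dimension at least two cannot be
realised as a bounded domain that is convex near even one boundary point, in
any local holomorphic coordinates. This is the local form of Siu's conjecture.
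We deduce it from a statement about the Teichm\"uller metric alone: no part of
it at infinity is holomorphically bi-Lipschitz to the Kobayashi metric of a
convex domain near a boundary point. We also show that no bounded realisation
has a smooth boundary point.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Fix a surface $S$ of finite type, having genus $g$ and $n$ punctures, and
suppose that $N:=3g-3+n$ is at least two. Its Teichm\"uller space $\T(S)$ is a
complex manifold of dimension $N$, and Royden~\cite{royden} proved that the
Teichm\"uller metric is its Kobayashi metric.

There are two ways to ask what this space looks like at infinity. The first is
intrinsic. Walsh~\cite{walsh} found the asymptotics of extremal length along
every Teichm\"uller ray, and used them to determine the Busemann points of the
horofunction boundary and the detour metric between them. The second is to
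choose a \emph{bounded realisation}, meaning a bounded domain $D\subset\C^N$
biholomorphic to $\T(S)$, and to look at $\partial D$. The Bers embedding gives
one such domain, but there are many others. By Royden's theorem, any regularity
of $\partial D$ would dictate how the Teichm\"uller metric behaves at infinity.
Here we show that the two most familiar kinds of regularity never occur.

We say that $p\in\partial D$ is a \emph{convex point} if there is a holomorphic
coordinate chart $\Phi:U\to\C^N$ about $p$ for which $\Phi(D\cap U)$ is convex.
Neither smoothness nor strict convexity is required.

\begin{theorem}
\label{thm:convex}
No bounded realisation of $\T(S)$ has a convex boundary point.
\end{theorem}

Siu~\cite{siu} conjectured that no bounded realisation is convex as a whole.
Markovic~\cite{markovic} proved this for closed surfaces, by showing that the
Carath\'eodory and Teichm\"uller metrics differ, and Gekhtman and
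Markovic~\cite{gm} extended his result to punctured surfaces. The local problem
was taken up by Gupta and Seshadri~\cite{gs}, who ruled out strictly convex
points when $S$ is closed. The strongest earlier results are those of Liu, Pu,
and Wang~\cite{lpw}. They rule out convex points having a local holomorphic
peak function, convex pieces of boundary having a complex hypersurface through
each point, and convex pieces of class $C^2$. This settles the case $N=2$, and
they leave the general case open.

The embedding plays no real part in our proof. We write $\kappa$ for the
Teichm\"uller norm of a tangent vector, and $k_\Omega$ for the infinitesimal
Kobayashi metric of a domain $\Omega$.

\begin{theorem}
\label{thm:metric}
Let $\Omega\subset\C^N$ be a bounded convex domain, and let
$\psi:\Omega\to\T(S)$ be holomorphic. Then, for every $p\in\partial\Omega$,
\begin{align*}
\liminf_{x\to p}\ \min_{v\neq0}\ \frac{\kappa(\dee\psi_x v)}{k_\Omega(x;v)}=0 .
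\end{align*}
\end{theorem}

The ratio here is never more than $1$. So the theorem says that $\psi$ is not
infinitesimally bi-Lipschitz near any boundary point.

To see where the difficulty lies, suppose that a convex point $p$ is the limit
of points of the thick part, and that the metric balls about these points
shrink to $p$. Then Frankel's rescaling method~\cite{frankel} shows that
$\T(S)$ is biholomorphic to a convex domain, which is impossible. However, if
$p$ lies on an analytic disc in the boundary, then the balls do not shrink.
Moreover, all points near $p$ might lie in the thin part. There the metric
resembles a product with the supremum metric~\cite{minsky}. The same phenomenon
appears in~\cite{walsh}, where rays whose vertical foliation has several
components give rise to the non-trivial parts of the horofunction boundary. The
product may be a polydisc, and then there is no contradiction at any one scale.

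For this reason we work throughout with \emph{Teichm\"uller products}, by which
we mean finite products of Teichm\"uller spaces of positive finite dimension.
For these we can say exactly when a convex point is possible.

\begin{theorem}
\label{thm:product}
A Teichm\"uller product has a bounded realisation with a convex boundary point
if and only if one of its factors has dimension one.
\end{theorem}

The main step is to show that every rescaling limit at a point of
differentiability of the boundary is flat on a dense open set. From this we
deduce that, once the boundary looks flat over a long enough range of scales,
it continues to do so at all smaller scales. This forces an open piece of the
original boundary to be foliated by parallel complex hyperplanes, which is
incompatible with a rigidity property of the Bers boundary. The results of
Markovic and Gekhtman--Markovic are used as an input; we do not reprove them.

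Our last result does not involve convexity. We call $p\in\partial D$ a
\emph{smooth point} if $D$ coincides near $p$ with one side of a real
hypersurface of class $C^\infty$.

\begin{theorem}
\label{thm:smooth}
No bounded realisation of $\T(S)$ has a smooth boundary point.
\end{theorem}

We do not know whether a piece of the boundary can be a non-convex hypersurface
of class $C^1$.

Section~\ref{sec:background} collects what we need about the Kobayashi metric
and convex domains. The rigidity property of the Bers boundary is the subject
of Section~\ref{sec:rigid}. We construct the rescaling limits in
Section~\ref{sec:rescaling}, and analyse them in Section~\ref{sec:tubes}, which
contains most of the work. Theorems~\ref{thm:convex}, \ref{thm:metric},
and~\ref{thm:product} are proved in Section~\ref{sec:convex}, and
Theorem~\ref{thm:smooth} in Section~\ref{sec:smooth}.

\section{Background}
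\label{sec:background}

We denote by $\Delta$ the unit disc and by $\HH$ the upper half-plane, and
normalise the Kobayashi metric so that $k_\Delta(0;v)=|v|$. Suppose that $X'$
is an open subset of a complex manifold $X$, and that $x\in X'$ is at Kobayashi
distance at least $R$ from $X\setminus X'$. A holomorphic disc in $X$ centred
at $x$ maps $\tanh(R)\Delta$ into $X'$, and so
\begin{align}
\label{eqn:localisation}
k_X(x;\cdot)\le k_{X'}(x;\cdot)\le\coth(R)\,k_X(x;\cdot).
\end{align}

Let $\Pi=\prod_i T_i$ be a Teichm\"uller product. Its Kobayashi metric, which
we again denote by $\kappa$, is the maximum of the Teichm\"uller norms of the
components. This metric is complete, and $\Pi$ and its metric balls are
contractible. We regard $\HH$ as a Teichm\"uller space, namely that of the
once-punctured torus. For a set $I$ of indices, we write
$\Pi_I:=\prod_{i\in I}T_i$. The corresponding components of a map $\psi$ into
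$\Pi$ are denoted by $\psi_i$ and $\psi_I$.

\begin{lemma}
\label{lem:markovic}
If a Teichm\"uller product is biholomorphic to a convex domain, then all its
factors have dimension one.
\end{lemma}
\begin{proof}
The Carath\'eodory and Kobayashi distances agree on bounded convex
domains~\cite{lempert}, and hence, by exhaustion, on all convex domains. Each
factor is a holomorphic retract of the product, so they agree on it too.
By~\cite{markovic,gm}, they differ on every Teichm\"uller space of finite
dimension at least two.
\end{proof}

\subsection{Convex domains}

A convex domain $\Omega\subset\C^N$ is \emph{proper} if it contains no complex
affine line. Its closure then contains none either. For $x\in\Omega$, define
\begin{align*}
B_\Omega(x):=\{v\in\C^N \mid x+\zeta v\in\Omega
   \text{ whenever } |\zeta|\le1\}.
\end{align*}
This is the open unit ball of a complex norm $\|\cdot\|_{\Omega,x}$, whose
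subscripts we omit when they are clear. The Euclidean norm is written
$|\cdot|$. By properness, there is a constant $C$ for each bounded subset of
$\Omega$ such that
\begin{align}
\label{eqn:euclid}
|v|\le C\|v\|_{\Omega,x},
\qquad\text{for all $x$ in this subset and all $v$}.
\end{align}
It is well known~\cite{graham} that
\begin{align*}
\tfrac12\|v\|_{\Omega,x}\le k_\Omega(x;v)\le\|v\|_{\Omega,x},
\end{align*}
and that these Finsler metrics are complete.

\begin{definition}
Let $\Omega$ be a proper convex domain, and let $\Pi$ be a Teichm\"uller
product of the same dimension. A holomorphic map $\psi:\Omega\to\Pi$ is
\emph{uniform} on a subset of $\Omega$ if there exists $c>0$ such that
$\kappa(\dee\psi_xv)\ge c\|v\|_{\Omega,x}$, for all $x$ in the subset and
all~$v$.
\end{definition}

The opposite inequality $\kappa(\dee\psi_xv)\le\|v\|_{\Omega,x}$ always holds.

For $b\in\partial\Omega$, let $E_\Omega(b)$ be the set of vectors $v$ such that
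$b+\zeta v\in\overline\Omega$ for all small $\zeta\in\C$. It is a complex
subspace, and a neighbourhood of $b$ in $b+E_\Omega(b)$ lies in
$\partial\Omega$. We will often use the following observation:
\begin{align}
\label{eqn:face}
\text{if $x_j\to b$, $v_j\to v$, and $\|v_j\|_{\Omega,x_j}$ is bounded, then
$v\in E_\Omega(b)$.}
\end{align}

\begin{lemma}
\label{lem:barrier}
Suppose that $E_\Omega(b)=\{0\}$, and let $U$ be a Euclidean ball centred at
$b$. Then, there is a pluriharmonic function $\chi$ on $\C^N$ that is positive
at $b$ and negative on $\overline\Omega\cap\partial U$.
\end{lemma}
\begin{proof}
Suppose not. The Hahn--Banach theorem then gives a probability measure $\mu$ on
$\overline\Omega\cap\partial U$ satisfying $\int f\,\dee\mu=f(b)$ for all
holomorphic polynomials~$f$. Take $b=0$, and let $L$ be the real span of the
support of $\mu$. The barycentre $0$ lies in the relative interior of the
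convex hull of the support. Hence $L\cap iL\subset E_\Omega(0)=\{0\}$. So some
complex quadratic form $f$ is real and positive definite on $L$. This gives
$\int f\,\dee\mu>0=f(0)$, a contradiction.
\end{proof}

\section{Rigid boundary points}
\label{sec:rigid}

Let $T$ be a Teichm\"uller space, and let $\beta$ be a Bers embedding of it. We
say that a point $\phi$ of the boundary of $\beta(T)$ is \emph{rigid} if,
whenever $\beta(X_j)$ converges to $\phi$ and the distance between $X_j$ and
$X'_j$ is bounded, $\beta(X'_j)$ also converges to $\phi$.

The next two lemmas go back to Shiga~\cite{shiga},
Imayoshi--Shiga~\cite{imayoshi_shiga}, and Tanigawa~\cite{tanigawa}. We include
the short proofs. In both, $G$ is either a half-plane or a plane domain bounded
by a rectifiable Jordan curve, so that the theorems of Fatou and Privalov hold
on $G$.

\begin{lemma}
\label{lem:rigid}
Let $f:G\to T$ be holomorphic. At almost every point of $\partial G$, the map
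$\beta\circ f$ has a non-tangential limit, and this limit either lies in
$\beta(T)$ or is rigid.
\end{lemma}
\begin{proof}
The limits exist because $\beta$ is bounded. To each point of the closure of
$\beta(T)$ is attached a Kleinian representation of the surface group. For each
non-trivial non-peripheral element, the square of its trace is a bounded
holomorphic function on $\beta(T)$ that extends continuously to the closure and
omits the value $4$ in the interior. By Privalov's theorem, almost every limit
therefore has no accidental parabolics.

Let $\phi$ be a boundary point with no accidental parabolics. Its group is
totally degenerate~\cite{bers}, that is, the invariant component is the whole
domain of discontinuity. Let $X_j$ and $X'_j$ be as in the definition of
rigidity, and let $\phi'$ be a limit point of $\beta(X'_j)$. The groups of
$X_j$ and $X'_j$ are conjugate by uniformly quasi-conformal maps, which are
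conformal on the component uniformising the base surface. In the limit, we get
a quasi-conformal conjugacy between the groups of $\phi$ and $\phi'$ that is
conformal on the domain of discontinuity. By Sullivan's
theorem~\cite{sullivan}, it is a M\"obius map. So $\phi'=\phi$.
\end{proof}

\begin{lemma}
\label{lem:bidisc}
Let $h:G\times\Delta\to T$ be holomorphic. Suppose that the non-tangential
limit of $\beta\circ h(\cdot,0)$ lies on the boundary of $\beta(T)$ at a set of
points of positive measure. Then, $h$ does not depend on its second variable.
\end{lemma}
\begin{proof}
Fix $\zeta\in\Delta$. The maps $h(\cdot,\zeta)$ and $h(\cdot,0)$ are a bounded
distance apart. By Lemma~\ref{lem:rigid}, their Bers coordinates have equal
limits on a set of positive measure. Privalov's theorem shows that the maps are
equal.
\end{proof}

For a Teichm\"uller product, $\beta$ will denote the product of Bers embeddings
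$\beta_i$ of the factors. We say that a convex domain $\Omega$ is a
\emph{cylinder} near $b\in\partial\Omega$ if it coincides near $b$ with
$\ell^{-1}(G)$, for some complex linear form $\ell$ and some convex plane
domain $G$.

\begin{lemma}
\label{lem:cylinder}
Suppose that $\Omega$ is a cylinder near $b$, with linear form $\ell$, and that
$\psi:\Omega\to\Pi$ is uniform near $b$. Then, there is a factor $T_i$ of
dimension one such that $\dee\psi_i$ vanishes on $\ker\ell$ throughout
$\Omega$.
\end{lemma}
\begin{proof}
Take $b=0$ and choose $u$ with $\ell(u)=1$. Let $G'$ be the intersection of $G$
with a small disc about $0$, and define $f(\lambda):=\psi(\lambda u)$ on $G'$.
For $\lambda$ near $0$, uniformity gives
$\kappa(f'(\lambda))\ge c/\dist(\lambda,\partial G')$. By the Cauchy estimates,
$f$ can not have a non-tangential limit in $\Pi$ at any point of $\partial G'$
near $0$. So, for some~$i$, the limit of $\beta_i\circ f_i$ lies on the Bers
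boundary at a set of points of positive measure.

Lemma~\ref{lem:bidisc} shows that $\psi_i(\lambda u+v)$ is independent of
$v\in\ker\ell$, for $v$ small. Thus $\dee\psi_i$ vanishes on $\ker\ell$ on an
open set, and hence everywhere. Since $\dee\psi$ is invertible near $b$, the
dimension of $T_i$ is one.
\end{proof}

\section{Rescaling}
\label{sec:rescaling}

We begin with a holomorphic and infinitesimal form of Minsky's product regions
theorem~\cite{minsky}.

\begin{lemma}
\label{lem:regions}
Let $X_k$ be a sequence in a Teichm\"uller product $\Pi$. After passing to a
subsequence, there exist a Teichm\"uller product $\Pi'$ of the same dimension,
radii $R_k\to\infty$, and holomorphic maps $\pi_k$ from the ball of radius
$R_k$ about $X_k$ to $\Pi'$, with the following properties.
\begin{enumerate}
\item
The sequence $\pi_k(X_k)$ converges.
\item
For each $R$, the ratio $\kappa(\dee\pi_kv)/\kappa(v)$ converges to $1$,
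uniformly over the non-zero vectors $v$ based in the ball of radius $R$ about
$X_k$.
\item
If the $i$th components of the $X_k$ project to a compact subset of moduli
space, then $T_i$ is a factor of $\Pi'$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat a single factor $T$, the Teichm\"uller space of a surface
$S'$. If the $X_k$ project to a compact set, we take the $\pi_k$ to be mapping
classes.

In the remaining case we use plumbing
coordinates~\cite{earle_marden,hubbard_koch}. Let $\Gamma$ be a multicurve, and
let $T_\Gamma$ be the product of the Teichm\"uller spaces of the components of
$S'\setminus\Gamma$. The quotient of $T$ by the Dehn twists about $\Gamma$ is
the complement of a divisor in a complex manifold $Q_\Gamma$, which contains
$T_\Gamma$ as the locus where all of $\Gamma$ is pinched. A neighbourhood of
$T_\Gamma$ in $Q_\Gamma$ is identified with a neighbourhood of
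$T_\Gamma\times\{0\}$ in $T_\Gamma\times\Delta^\Gamma$. In these coordinates
$(Y,(t_\gamma)_\gamma)$, the divisor is $\prod_\gamma t_\gamma=0$.

After applying mapping classes and taking a subsequence, we may assume that
$X_k$ converges in $Q_\Gamma$ to a point of $T_\Gamma$, for some $\Gamma$.
Hyperbolic lengths change by a factor of at most $e^{2R}$ over a ball of radius
$R$~\cite{wolpert}. Therefore, the balls of radius $R$ about the $X_k$
accumulate in $Q_\Gamma$ only on a compact subset of $T_\Gamma$, and so they
eventually lie over the plumbing neighbourhood. On such a ball, choose branches
$\tau_\gamma$ of $(2\pi i)^{-1}\log t_\gamma$, and define
\begin{align*}
\pi_k:=\Big(Y,\Big(\frac{\tau_\gamma-\re\tau_\gamma(X_k)}
                        {\im\tau_\gamma(X_k)}\Big)_{\gamma}\Big),
\qquad\text{with values in }\Pi':=T_\Gamma\times\HH^\Gamma .
\end{align*}
The first property is clear. Since $\im\tau_\gamma(X_k)$ tends to infinity,
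$\pi_k$ has a holomorphic inverse on any given ball of $\Pi'$, once $k$ is
large. Applying~(\ref{eqn:localisation}) to the domains of $\pi_k$ and of its
inverse gives the second property.
\end{proof}

We combine this with the affine rescaling of Frankel~\cite{frankel}.
Convergence of convex domains is meant in the local Hausdorff sense. Under such
convergence, the balls $B_\Omega(x)$ converge too.

\begin{lemma}
\label{lem:rescale}
Let $\psi:\Omega\to\Pi$ be a holomorphic map from a proper convex domain to a
Teichm\"uller product of the same dimension, and let $x_k\in\Omega$. Let $A_k$
be complex affine automorphisms of $\C^N$ that send the $x_k$ to one fixed
point, and whose linear parts send the sets $B_\Omega(x_k)$ to sets lying
between two fixed balls about $0$.

Then, along a subsequence, $A_k\Omega$ converges to a proper convex domain
$\Omega'$, and there is a holomorphic map $\psi':\Omega'\to\Pi'$ such that
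\begin{align*}
\frac{\kappa(\dee\psi'_xv)}{\|v\|_{\Omega',x}}
   =\lim_{k\to\infty}
     \frac{\kappa(\dee(\psi\circ A_k^{-1})_xv)}{\|v\|_{A_k\Omega,x}},
\qquad\text{for all $x\in\Omega'$ and $v\ne0$}.
\end{align*}
Here $\Pi'$ is the product given by Lemma~\ref{lem:regions} for the sequence
$\psi(x_k)$.
\end{lemma}
\begin{proof}
The domains $A_k\Omega$ contain a fixed ball, so a subsequence converges to a
convex domain $\Omega'$. It is proper because $B_{\Omega'}(A_kx_k)$ is bounded.
Holomorphic maps do not increase Kobayashi distances. So the maps
$\pi_k\circ\psi\circ A_k^{-1}$ are eventually defined on each compact subset of
$\Omega'$, and they form a normal family. Let $\psi'$ be a limit, and use
Lemma~\ref{lem:regions}(2).
\end{proof}

From now on $N\ge2$. We write points of $\C^N$ as $(z,w)\in\C^{N-1}\times\C$,
and set $e:=(0,1)$.

\begin{definition}
A \emph{tube} is a proper convex domain of the form
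\begin{align*}
W=\{(z,w)\mid z\in K,\ \im w>P(z)\},
\end{align*}
where $K\subset\C^{N-1}$ is a convex domain and $P:K\to\R$ is a convex
function. A \emph{tube chart} is a holomorphic map from a tube to a
Teichm\"uller product of dimension $N$ that is uniform on
$\{(z,w)\in W\mid z\in K'\}$, for each compact $K'\subset K$.
\end{definition}

Tube charts will arise in the following setting.

\begin{definition}
\label{def:standard}
A holomorphic map $\psi:\Omega\to\Pi$ is in \emph{standard position} if
\begin{enumerate}
\item
$\Omega$ is a convex domain contained in a Euclidean ball $U$ centred at $0$;
\item
$\psi$ is uniform on $\Omega\cap U'$, for every compact $U'\subset U$;
\item
$\Omega$ coincides near $0$ with $\{\im w>\rho(z,\re w)\}$, where $\rho$ is a
convex function that vanishes at $0$ and is differentiable there with
derivative zero.
\end{enumerate}
\end{definition}

\begin{lemma}
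\label{lem:tube}
Let $\psi:\Omega\to\Pi$ be in standard position. Let $b_k\in\partial\Omega$
converge to $0$, and let $y_k>0$ converge to zero. Then, along a subsequence,
there are affine automorphisms $A_k$, satisfying $A_k(b_k+wy_ke)=(0,w)$ for all
$w\in\C$, such that
\begin{enumerate}
\item
$A_k\Omega$ converges to a tube $W$, with $0\in K$ and $P(0)=0$;
\item
$A_k^{-1}$ converges to a linear map $L$, with $Le=0$;
\item
$W$ is the domain of a tube chart.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_k:=b_k+iy_ke$. Since $\rho$ is Lipschitz near $0$, the norm of $y_ke$ at
$x_k$ is bounded above and below. So we may choose the $A_k$ to satisfy both
the stated identity and the hypothesis of Lemma~\ref{lem:rescale}. That lemma
gives a limit $\psi':W\to\Pi'$.

Let $\zeta\in\HH$. As $\rho$ has derivative zero at $0$, there is $\epsilon>0$
with $\epsilon\zeta e\in\Omega$. For large $k$, we have
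$x_k+\epsilon\zeta e\in\Omega$, and so $A_k\Omega$ contains the segment from
$ie$ to $(i+\epsilon\zeta/y_k)e$. Hence $\zeta e$ is a recession direction of
$W$. The recession cone is closed, so it contains $\pm e$ as well as $ie$.
Thus $W$ is a tube. It contains $ie$ and has $0$ on its boundary, and so
$P(0)=0$.

By~(\ref{eqn:euclid}), the maps $A_k^{-1}$ are bounded, and we may assume that
they converge. The limit $L$ is linear since $b_k\to0$, and $Le=0$ since
$y_k\to0$. The set $L(W)$ is open in the image of $L$ and is contained in
$\overline U$. It is therefore contained in $U$. Since $L(z,w)$ depends only on
$z$, the part of $W$ lying over a compact subset of $K$ is mapped by $L$ into a
compact subset of $U$. By Lemma~\ref{lem:rescale}, $\psi'$ is uniform on this
part.
\end{proof}

\section{Tube charts}
\label{sec:tubes}

Our aim in this section is to prove the following.

\begin{proposition}
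\label{prop:dense}
Let $\psi:W\to\Pi$ be a tube chart. Then, $P$ is locally affine on a dense open
subset of $K$.
\end{proposition}

Affine means real affine here. We argue by contradiction. So, until the
proposition is proved, we assume that there is a non-empty open set $O$,
relatively compact in $K$, such that $P$ is not affine on any non-empty open
subset of $O$. We are free to shrink~$O$.

For $z\in K$, write
\begin{align*}
b_z:=(z,iP(z)),\qquad H_z:=\{b_z+we\mid w\in\HH\},
\qquad\text{and}\qquad E(z):=E_W(b_z).
\end{align*}
The subspace $E(z)$ does not contain $e$. If it has dimension $N-1$, then $P$
is affine near $z$. Therefore,
\begin{align}
\label{eqn:codim}
\dim E(z)\le N-2,\qquad\text{for all $z\in O$}.
\end{align}

We say that a complex subspace $E$ \emph{has radius $r$ at $z$} if
$b_z+v\in\overline W$ for all $v\in E$ with $|v|\le r$. In this case, $x+v\in W$
for all $x\in H_z$ and all $v\in E$ with $|v|<r$.

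\subsection{Splitting the factors}

The first lemma shows that the analytic discs in the boundary account for
exactly some of the factors of $\Pi$.

\begin{lemma}
\label{lem:split}
After shrinking $O$, there exist an integer $m\le N-2$, a radius $r>0$, a set of
indices $I$, a point $z_0\in O$, and subspaces $E_z$, for $z\in O$, such that
\begin{enumerate}
\item
each $E_z$ has dimension $m$, and has radius $r$ at $z$;
\item
$\dee\psi_I$ vanishes on $E_z$ at every point of $H_z$;
\item
$E_{z_0}=E(z_0)$;
\item
$\dim\Pi_I=N-m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C(m,r)$ be the set of $z\in O$ at which some subspace of dimension $m$ has
radius $r$. It is closed in $O$. Choose $m$ as large as possible so that some
$C(m,r)$ has non-empty interior, and shrink $O$ to lie inside this set. The sets
$C(m+1,1/j)$, for $j\ge1$, are nowhere dense. So $\dim E(z)=m$ on a residual
subset of $O$.

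Define $f_z(w):=\beta\circ\psi(b_z+we)$ on $\HH$. Its boundary values $f^*_z$
belong to the Hilbert space
$\mathcal H:=L^2(\R,\dee s/(1+s^2);\C^N)$. The map $z\mapsto f_z^*$, from $O$ to
$\mathcal H$, is the pointwise limit of the continuous maps
$z\mapsto f_z(\cdot+i/j)$. By Baire's theorem, its points of continuity form a
residual set. Call $z$ \emph{typical} if it is such a point and $\dim E(z)=m$.

Let $I(z)$ be the set of $i$ for which the $i$th component of $f_z^*$ lies on
the Bers boundary on a set of positive measure. There are finitely many
possibilities for $I(z)$. So, after shrinking $O$ again, there is a set $I$ such
that the typical points with $I(z)=I$ are dense in $O$. At these points, take
$E_z:=E(z)$. Then~(1) holds, and~(2) follows from Lemma~\ref{lem:bidisc}.
Both properties pass to limits, and this gives a suitable $E_z$ at every other
point of $O$. Let $z_0$ be a typical point with $I(z_0)=I$, so that~(3) holds.

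Since $\dee\psi$ is invertible, (2) implies that $\dim\Pi_I\le N-m$. It remains
to prove the opposite inequality.

Choose a complex subspace $V$ that contains $e$ and is complementary to
$E(z_0)$. Let $x_{s,y}:=b_{z_0}+(s+iy)e$, for $s\in\R$ and $y>0$. The norm at
$x_{s,y}$ does not depend on $s$. For each $y$, choose a basis $\{v_l(y)\}_l$ of
$V$ consisting of unit vectors for this norm, such that every unit vector of
$V$ has coordinates of modulus at most one. A basis of unit vectors having
maximal determinant will do. By~(\ref{eqn:euclid}) and~(\ref{eqn:face}), each
$|v_l(y)|$ tends to zero with~$y$.

Let $|\zeta|=1/2$. We may write
\begin{align*}
\beta\circ\psi\big(x_{s,y}+\zeta v_l(y)\big)=f_{z'}(s+s'+iy'),
\end{align*}
where $z'$, $s'$, and $y'>0$ do not depend on $s$, and $(z',s',y')$ converges to
$(z_0,0,0)$ as $y\to0$, uniformly in $\zeta$. As a function of $s$, the
right-hand side is a translate of a Poisson integral of $f^*_{z'}$. The
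operators involved are uniformly bounded on $\mathcal H$, and converge strongly
to the identity. Also, $f^*_{z'}$ converges to $f^*_{z_0}$, because $z_0$ is
typical. So the right-hand side converges in $\mathcal H$ to $f_{z_0}^*$,
uniformly in $\zeta$. By Cauchy's formula, the functions
\begin{align*}
s\mapsto\dee(\beta\circ\psi)_{x_{s,y}}\,v_l(y)
\end{align*}
converge to zero in $\mathcal H$. Along some sequence $y\to0$, they converge to
zero almost everywhere.

Choose $s$ at which this happens for every $l$, and at which
$\psi_j(x_{s,y})$ converges in $T_j$ for every $j\notin I$. Almost every $s$ has
both properties. On a compact subset of $T_j$, the Teichm\"uller norm is
comparable to the Euclidean norm in Bers coordinates. Hence, for $j\notin I$,
the norm $\kappa(\dee\psi_jv)$ at $x_{s,y}$ tends to zero along our sequence,
uniformly over the unit vectors $v\in V$. Since $\psi$ is uniform, $\dee\psi_I$
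must eventually be injective on $V$. Thus $\dim\Pi_I\ge N-m$.
\end{proof}

We keep the notation of this lemma and its proof. Write $b:=b_{z_0}$, and
consider the slice
\begin{align*}
\Sigma:=W\cap(b+V).
\end{align*}
It is a proper convex domain of dimension $N-m$, and $E_\Sigma(b)=\{0\}$. On
$V$, the norms defined by $\Sigma$ and by $W$ agree. Let $\pi:\Sigma\to\Pi_I$ be
the restriction of $\psi_I$.

\begin{lemma}
\label{lem:slice}
The map $\pi$ is uniform near $b$.
\end{lemma}
\begin{proof}
As $z$ tends to $z_0$, every limit point of $E_z$ is contained in $E(z_0)$. So
$E_z$ converges to $E(z_0)$, and is uniformly transverse to $V$ for $z$ near
$z_0$.

Let $x\in\Sigma\cap H_z$ be near $b$, and let $v\in V$. By
Lemma~\ref{lem:split}, $\dee\psi_x$ maps $E_z$ onto the tangent space of the
product of the factors not in $I$. So there is $u\in E_z$ such that
$\dee\psi_x(v-u)$ has no component in these factors. Then,
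\begin{align*}
\kappa(\dee\pi_xv)=\kappa(\dee\psi_x(v-u))\ge c\|v-u\|.
\end{align*}
On the other hand, using in turn that $E_z$ has radius $r$, transversality,
and~(\ref{eqn:euclid}),
\begin{align*}
\|u\|\le|u|/r\le C'|v-u|\le C''\|v-u\|.
\end{align*}
Therefore, $\|v\|\le(1+C'')\|v-u\|$, and the result follows.
\end{proof}

\subsection{Finding thick points}

Let $U$ be a ball in $b+V$ centred at $b$. We take it small enough that its
closure lies over $O$, that $\pi$ is uniform on $\Sigma\cap U$, and that the
subspaces $E_z$ that occur over $U$ are transverse to $V$. Let $\chi$ be the
function given by Lemma~\ref{lem:barrier} for $\Sigma$, $b$, and $U$, and
define
\begin{align*}
\Sigma^+:=\{x\in\Sigma\cap U\mid\chi(x)>0\}.
\end{align*}
This set is non-empty, and lies at positive Euclidean distance from
$\partial U$.

If $x\in\Sigma^+$, then every short enough path in $\Pi_I$ starting at $\pi(x)$
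lifts to a path in $\Sigma\cap U$ starting at $x$, and the bound on the length
does not depend on $x$. Indeed, the lift is short for the norm of $\Sigma$. It
can not reach $\partial\Sigma$, by completeness, nor $\partial U$,
by~(\ref{eqn:euclid}). It follows that small holomorphic discs through $\pi(x)$
lift to holomorphic discs through~$x$.

\begin{lemma}
\label{lem:thick}
For each $i\in I$, the factor $T_i$ has dimension one.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the quotient of $T_i$ by a torsion-free subgroup of finite
index in the mapping class group. It is a smooth quasi-projective variety. Fix
a point $o\in\mathcal M$ and a compact neighbourhood $\mathcal K$ of it. Let
$\varpi:\Sigma\to\mathcal M$ be the map induced by $\psi_i$. We claim that
$\varpi(\Sigma\cap U)$ meets $\mathcal K$.

Take $x\in\Sigma^+$. By Bertini's theorem, $\mathcal M$ contains a closed smooth
irreducible algebraic curve $C$ passing through $o$ and $\varpi(x)$. Let $D_0$
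be a small closed disc in $C$ about $o$, contained in the interior of
$\mathcal K$. There is a smooth function $u$ on $C$ that is strictly subharmonic
outside $D_0$ and tends to $-\infty$ at each puncture. To construct it, solve
Poisson's equation on the compactification of $C$. As source, take the sum of a
smooth positive area form, a positive point mass at each puncture, and a smooth
negative form supported in $D_0$, with total mass zero.

On the set $M:=\Sigma\cap U\cap\varpi^{-1}(C)$, consider the function
\begin{align*}
h:=u\circ\varpi+A\chi,
\end{align*}
where $A$ is so large that $h(x)>\max u$. It is bounded above. Let $x_j$ be a
maximising sequence, with $h(x_j)\ge h(x)$. Then $x_j\in\Sigma^+$, and
$u(\varpi(x_j))$ is bounded below. So we may assume that $\varpi(x_j)$ converges
to a point $a\in C$.

Let $D_1$ be a small disc in $C$ about $a$. For large $j$, lift it to a disc in
$T_i$ through $\psi_i(x_j)$, keep the other components of $\pi(x_j)$ fixed, and
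lift the result through $\pi$. We obtain holomorphic maps $\lambda_j:D_1\to M$
with $\varpi\circ\lambda_j$ equal to the identity and $x_j$ in the image. They
are bounded, so a subsequence converges to a holomorphic map $\lambda$. The
function $u+A\,\chi\circ\lambda$ attains its maximum at $a$, and its second term
is harmonic. Hence $a\in D_0$. This proves the claim.

The ball $U$ may be arbitrarily small. So there is a sequence $x_k$ in $\Sigma$
converging to $b$ with $\varpi(x_k)\in\mathcal K$. Apply
Lemma~\ref{lem:rescale} to $\pi$ at these points. We get a map
$\pi':\Sigma'\to\Pi'$, and $T_i$ is a factor of $\Pi'$. Since
$E_\Sigma(b)=\{0\}$, the sets $B_\Sigma(x_k)$ shrink to $\{0\}$,
by~(\ref{eqn:euclid}) and~(\ref{eqn:face}). Thus $A_k^{-1}$ converges to the
constant map $b$, and $\pi'$ is uniform on the whole of $\Sigma'$.

As $\Sigma'$ is complete, the local biholomorphism $\pi'$ has the path lifting
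property, and is therefore a covering map. As $\Pi'$ is simply connected, $\pi'$
is a biholomorphism. We now apply Lemma~\ref{lem:markovic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
By Lemma~\ref{lem:thick}, we may identify $\Pi_I$ with the polydisc $\Delta^d$,
where $d:=N-m\ge2$. Let $\tau_1,\dots,\tau_d$ be the components of $\pi$. They
are local coordinates on $\Sigma\cap U$; let $Z_1,\dots,Z_d$ be the
corresponding coordinate vector fields.

Take $x\in\Sigma^+$, and let $M$ be the closed complex curve in $\Sigma\cap U$
on which $\tau_2,\dots,\tau_d$ take the same values as at $x$. By
Lemma~\ref{lem:slice}, the norms $\|Z_l\|$ are bounded on $M$, for $l\ge2$. So
the function
\begin{align*}
u:=\log|Z_2\wedge\dots\wedge Z_d|
\end{align*}
is subharmonic and bounded above on $M$. Let $h:=u+A\chi$, where $A$ is so large
that $h(x)>\sup_M u$. The set of points of $M$ where $h\ge h(x)$ is contained in
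$\Sigma^+$. It is not compact, for otherwise the maximum principle would show
that $M$ has a compact component. So it contains a sequence $x_j$ converging to
a point of $\partial\Sigma\cap U$. This point has the form $b_z+se$, with
$z\in O$ and $s\in\R$.

Along this sequence, $u$ is bounded below. Passing to a subsequence, the vectors
$Z_2(x_j),\dots,Z_d(x_j)$ therefore converge to linearly independent vectors of
$V$. These lie in $E(z)$, by~(\ref{eqn:face}) and the invariance of $W$ under
real translations. But $E(z)$ also contains $E_z$, which is transverse to $V$.
Hence
\begin{align*}
\dim E(z)\ge(d-1)+m=N-1,
\end{align*}
contradicting~(\ref{eqn:codim}).
\end{proof}

\subsection{Growth of volume}

When $b\in\partial\Omega$ and $b+iye\in\Omega$, define
\begin{align*}
F_\Omega(b,y):=y^{-2}\vol B_\Omega(b+iye).
\end{align*}
The factor $y^{-2}$ removes the contribution of the direction $e$, so this
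quantity measures the size of the ball in the remaining directions.

\begin{lemma}
\label{lem:growth}
Let $\psi:W\to\Pi$ be a tube chart, and let $z\in K$.
\begin{enumerate}
\item
If $P$ is affine near $z$, then $F_W(b_z,y)$ has a finite positive limit as
$y\to0$.
\item
If $P$ is affine on $K$, then $F_W(b_z,y)$ is independent of $y$.
\item
If $P$ is not affine on $K$, then there is $c>0$ such that $F_W(b_z,y)\ge cy^2$
for all $y\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every real affine function of $z$ is the imaginary part of a complex affine one.
So, in the first two cases, we may change coordinates, preserving $e$ and the
volume, to make $z=0$, $P\ge0$, and $P=0$ near $0$. Dividing $w$ by $y$, we see
that $F_W(0,y)$ is the volume of the ball at $ie$ for the tube defined by $P/y$.
This volume decreases as $y$ decreases, is bounded away from zero, and is
constant if $P=0$. This proves~(1) and~(2).

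Suppose that $P$ is not affine. An affine function agreeing with $P$ on an open
set is a minorant of $P$ on all of $K$. So, by Proposition~\ref{prop:dense},
there are two open sets on which $P$ is affine with different linear parts. Over
them, $W$ is a cylinder, with linear forms $\ell_1\neq\ell_2$ satisfying
$\ell_1(e)=\ell_2(e)=1$. By Lemma~\ref{lem:cylinder}, there are two
one-dimensional factors, say $T_1$ and $T_2$, such that $\dee\psi_1$ is
everywhere a multiple of $\ell_1$, and $\dee\psi_2$ of $\ell_2$. These factors
are distinct, since $\ell_1$ and $\ell_2$ are independent.

Let $x_y:=b_z+iye$, and let $\mathcal B_y$ be the set of $v$ such that
$\kappa(\dee\psi_{x_y}v)<1$. Since $\kappa$ is a maximum over the factors,
$(\ell_1,\ell_2)$ maps $\mathcal B_y$ onto a product of two discs, and the
fibres are translates of $\mathcal B_y\cap V_0$, where
$V_0:=\ker\ell_1\cap\ker\ell_2$.

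Now $\mathcal B_y$ contains $B_W(x_y)$. The latter contains $\zeta e$ for all
$|\zeta|<y$, so each of the two discs has radius at least $y$. It also contains
$B_W(x_1)$ when $y\ge1$, so the volume of the fibres is bounded below. Thus
$\vol\mathcal B_y\ge c'y^4$. By uniformity, $B_W(x_y)$ contains a fixed multiple
of $\mathcal B_y$, and~(3) follows.
\end{proof}

\section{Convex boundary points}
\label{sec:convex}

In the next two lemmas, $\psi:\Omega\to\Pi$ is in standard position. For
$b\in\partial\Omega$ near $0$ and $y>0$ small, we say that the pair $(b,y)$ is
\emph{stable} if
\begin{align*}
F_\Omega(b,2y)<\sqrt2\,F_\Omega(b,y).
\end{align*}
This is an open condition.

\begin{lemma}
\label{lem:persist}
Every neighbourhood of $0$ in $\partial\Omega$ contains a non-empty open set $O$
for which there is $y_0>0$ such that $(b,2^{-j}y_0)$ is stable, for all
$b\in O$ and all integers $j\ge0$.
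\end{lemma}
\begin{proof}
We first find long runs of stable scales. Apply Lemma~\ref{lem:tube} to any
sequence, obtaining a tube $W$ and maps $A_k\to L$, in the sense that
$A_k^{-1}$ converges to $L$. Fix a positive integer $J$. By
Proposition~\ref{prop:dense}, there is $z\in K$, with $|Lb_z|<1/J$, near which
$P$ is affine. By Lemma~\ref{lem:growth}(1), there is $t>0$ such that
\begin{align*}
F_W(b_z,2^{j+1}t)<\sqrt2\,F_W(b_z,2^jt),\qquad\text{for $0\le j\le J$}.
\end{align*}
The $A_k$ preserve ratios of volumes, and they preserve the direction $e$. So,
for large $k$, the same inequalities hold for $\Omega$, with $b_z$ replaced by
the boundary point directly below $A_k^{-1}(b_z+ite)$, and $t$ by the height
above it. They also hold at all nearby boundary points. We conclude that there
are a non-empty open set $O_J\subset\partial\Omega$, within distance $2/J$ of
$0$, and a number $t_J<2^{-J}/J$, such that $(b,2^jt_J)$ is stable for all
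$b\in O_J$ and $0\le j\le J$.

We claim that, for $J$ large enough, we may take $O:=O_J$ and $y_0:=t_J$.
Suppose not. Then, for infinitely many $J$, there is $b_J\in O_J$ such that
$(b_J,2^{-j}t_J)$ is not stable for some $j\ge1$. Take the least such $j$, and
let $y_J:=2^{-j}t_J$. So $(b_J,y_J)$ is not stable, but $(b_J,2^ly_J)$ is, for
$1\le l\le J$. Applying Lemma~\ref{lem:tube} to these points and heights gives a
tube chart, on a tube $W'$, for which
\begin{align*}
F_{W'}(0,2)&\ge\sqrt2\,F_{W'}(0,1),\qquad\text{and}\\
F_{W'}(0,2^{l+1})&\le\sqrt2\,F_{W'}(0,2^l),\qquad\text{for all $l\ge1$}.
\end{align*}
By Lemma~\ref{lem:growth}(2), the first inequality shows that the function
defining $W'$ is not affine. By Lemma~\ref{lem:growth}(3), the others show that
it is.
\end{proof}

\begin{lemma}
\label{lem:flat}
Every neighbourhood of $0$ contains a point of $\partial\Omega$ near which
$\Omega$ is a cylinder.
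\end{lemma}
\begin{proof}
Take $O$ and $y_0$ from Lemma~\ref{lem:persist}. Shrinking $O$, we may assume
that it is the graph of $\rho$ over a ball in the space of the variables
$(z,\re w)$, that $\rho$ is Lipschitz there, and that $F_\Omega(\cdot,y_0)$ is
bounded below on $O$. Then,
\begin{align}
\label{eqn:lowerF}
F_\Omega(b,y)\ge c\,y^{1/2},
\qquad\text{for all $b\in O$ and all $y$ of the form $2^{-j}y_0$}.
\end{align}
In what follows, $y$ has this form, and the positive constants $c$ and $C$
depend on neither $b$ nor $y$.

A subgradient of $\rho$ at a point $b\in O$ gives a supporting half-space
$\{x\mid\im\ell(x-b)>0\}$ of $\Omega$, where
\begin{align*}
\ell(z,w)=(1-i\alpha)(w-a\cdot z),
\end{align*}
with $\alpha\in\R$ and $a\in\C^{N-1}$ both bounded. We will show that $a$ is the
same for all points of $O$ and all subgradients.

Let $B:=B_\Omega(b+iye)$. We have $|\ell|\le y$ on $B$. Since the central
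section of a symmetric convex body is the largest of the sections parallel to
it, (\ref{eqn:lowerF}) shows that $B\cap\ker\ell$ has volume at least
$cy^{1/2}$. This set is convex, balanced, and uniformly bounded. If some complex
linear form of norm one is bounded by $r$ on it, then its volume is at most
$Cr^2$. It therefore contains the Euclidean ball of radius $cy^{1/4}$ in
$\ker\ell$.

Let $b'$, $\ell'$, and $a'$ be a second choice of the same data. For $v\in B$,
we have $|\ell'(v)|\le\im\ell'(b+iye-b')$. Taking $v=(u,a\cdot u)$, with $|u|$
comparable to $y^{1/4}$, we get
\begin{align}
\label{eqn:turning}
|a-a'|\le Cy^{-1/4}\big(y+\im\ell'(b-b')\big).
\end{align}

Now take any two points of the ball over which $O$ lies, and any subgradients at
them. Let $\eta$ be the vector from the first point to the second. Divide the
segment between them into $J$ equal parts, where $J$ is a power of two, and
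choose subgradients at the intermediate points. This gives subgradients $g_j$,
and corresponding $b_j$, $\ell_j$, and $a_j$, for $0\le j\le J$. By convexity,
\begin{align*}
\im\ell_{j+1}(b_j-b_{j+1})\le\frac1J\,(g_{j+1}-g_j)\cdot\eta .
\end{align*}
The sum of the right-hand sides telescopes, and is at most $C/J$.
Applying~(\ref{eqn:turning}) to consecutive points, with $y:=y_0/J^2$, we obtain
\begin{align*}
|a_0-a_J|\le CJ^{1/2}\Big(J\cdot\frac1{J^2}+\frac1J\Big).
\end{align*}
Letting $J$ tend to infinity shows that $a$ is constant.

Near a point of $O$, the domain $\Omega$ is the interior of the intersection of
these supporting half-spaces. Each is defined by a condition on $w-a\cdot z$
alone, so $\Omega$ is a cylinder there.
\end{proof}

\begin{proposition}
\label{prop:main}
Let $\Omega$ be a bounded convex domain of dimension $N\ge2$, and let
$\psi:\Omega\to\Pi$ be uniform near some point of $\partial\Omega$. Then, $\Pi$
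has a factor of dimension one.
\end{proposition}
\begin{proof}
The boundary of a convex domain is differentiable at a dense set of points.
Choose such a point near which $\psi$ is uniform, and use it as the origin of
unitary coordinates in which $ie$ is the inward normal. Replace $\Omega$ with
$\Omega\cap U$, where $U$ is a small ball about the origin.
By~(\ref{eqn:euclid}), this changes the norms only by a bounded factor over each
compact subset of $U$. So $\psi$ is now in standard position. The result follows
from Lemmas~\ref{lem:flat} and~\ref{lem:cylinder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
If the limit inferior were positive, then $\psi$ would be uniform near $p$. This
is excluded by Proposition~\ref{prop:main}, since $\T(S)$ is a single factor of
dimension at least two.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:convex} and~\ref{thm:product}]
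Let $D$ be a bounded domain, and let $\Psi:D\to\Pi$ be a biholomorphism onto a
Teichm\"uller product, whose dimension we may assume is at least two. Suppose
that $p\in\partial D$ is a convex point, with chart $\Phi:U\to\C^N$. Shrinking
$U$, we may assume that $\Omega:=\Phi(D\cap U)$ is bounded. Because $D$ is
bounded, the Kobayashi distance in $D$ from a point near $p$ to $D\setminus U$
is bounded below. By~(\ref{eqn:localisation}), the map
$\Psi\circ\Phi^{-1}:\Omega\to\Pi$ is uniform near $\Phi(p)$. So $\Pi$ has a
factor of dimension one, by Proposition~\ref{prop:main}. In particular, $\Pi$ is
not $\T(S)$.

Conversely, a product having a factor of dimension one can be realised as
$\Delta\times D'$, with $D'$ bounded. Every point of $\partial\Delta\times D'$
is convex.
\end{proof}

\section{Smooth boundary points}
\label{sec:smooth}

Let $D$ be a bounded realisation of $\T(S)$. In this section, we regard the Bers
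embedding $\beta$ as a bounded holomorphic map on $D$. Its Jacobian determinant
vanishes nowhere.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Suppose that $D$ has a smooth point. The domain is pseudoconvex, since its
Kobayashi metric is complete. Moving to a nearby point, we may assume that the
Levi form has constant rank. If it is non-degenerate, then the point is strictly
pseudoconvex, and hence is a convex point. This is ruled out by
Theorem~\ref{thm:convex}.

So the Levi form has a kernel, and the boundary is smoothly foliated by complex
manifolds tangent to this kernel~\cite{freeman}. Choose coordinates in which $D$
is given near $0$ by $\im w>\rho(z,\re w)$, with $\rho$ smooth and $\rho(0)=0$.
For $b\in\partial D$ near $0$, there are holomorphic discs
$\lambda_b:\Delta\to\partial D$, with $\lambda_b(0)=b$, such that
$Z(b):=\lambda_b'(0)$ is non-zero and depends smoothly on $b$. For small $y>0$,
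the translate $\lambda_b+iye$ is a holomorphic disc in $D$.

We restrict attention to the line $z=0$. Near the origin, it meets $D$ in a
plane domain $G$ bounded by a smooth arc $\Gamma$. By Lemma~\ref{lem:rigid}, for
almost every $b\in\Gamma$, the point $\beta(b+iye)$ converges as $y\to0$ to a
rigid point. The same limit is then obtained along the discs $\lambda_b+iye$,
and along the Euclidean balls of radius $cy$ about $b+iye$, for a small constant
$c$. By the Cauchy estimates, the two quantities
\begin{align}
\label{eqn:two}
\dee\beta_{b+iye}\,Z(b)\qquad\text{and}\qquad y\,|\dee\beta_{b+iye}|
\end{align}
are bounded, and converge to zero for almost every $b\in\Gamma$.

Extend $Z$ from $\Gamma$ to a smooth $\C^N$-valued function $\tilde Z$ of $w$,
in such a way that $\bar\partial\tilde Z$ vanishes to infinite order on
$\Gamma$. Define $f:=\dee\beta\,\tilde Z$ on $G$, and $f:=0$ on the other side
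of $\Gamma$. Since $\tilde Z(b+iye)-Z(b)=O(y)$, our estimates
on~(\ref{eqn:two}) show that $f$ is bounded and has vertical boundary limit zero
almost everywhere on $\Gamma$. Applying Stokes' theorem above the translates of
$\Gamma$, we find that the distribution $\bar\partial f$ equals
$\dee\beta\,\bar\partial\tilde Z$ on $G$ and zero elsewhere, with no term
supported on $\Gamma$.

Each derivative of $\beta$ grows at most like a power of $1/y$, so
$\bar\partial f$ is smooth across $\Gamma$. By elliptic regularity, so is $f$.
As $f$ vanishes on one side, it vanishes to infinite order on $\Gamma$. Since
$\tilde Z$ is bounded away from zero near $\Gamma$, it follows that
\begin{align*}
|\det\dee\beta|\le C\,|f|\,|\dee\beta|^{N-1}\le C'\,|f|\,y^{1-N}
   \longrightarrow0,\qquad\text{as $y\to0$}.
\end{align*}
Thus the holomorphic function $\det\dee\beta$ on $G$ vanishes on a boundary arc,
and hence identically. This is a contradiction.
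\end{proof}

\begin{thebibliography}{99}

\bibitem{bers}
L.~Bers.
On boundaries of Teichm\"uller spaces and on Kleinian groups.~I.
\emph{Ann. of Math. (2)}, 91:570--600, 1970.

\bibitem{earle_marden}
C.~J. Earle and A.~Marden.
Holomorphic plumbing coordinates.
In \emph{Quasiconformal mappings, Riemann surfaces, and Teichm\"uller spaces},
Contemp. Math. 575. Amer. Math. Soc., 2012.

\bibitem{frankel}
S.~Frankel.
Complex geometry of convex domains that cover varieties.
\emph{Acta Math.}, 163:109--149, 1989.

\bibitem{freeman}
M.~Freeman.
Local complex foliation of real submanifolds.
\emph{Math. Ann.}, 209:1--30, 1974.

\bibitem{gm}
D.~Gekhtman and V.~Markovic.
Classifying complex geodesics for the Carath\'eodory metric on low-dimensional
Teichm\"uller spaces.
\emph{J. Anal. Math.}, 140, 2020. arXiv:1711.04722.

\bibitem{graham}
I.~Graham.
Sharp constants for the Koebe theorem and for estimates of intrinsic metrics on
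convex domains.
In \emph{Several complex variables and complex geometry, Part 2}, Proc. Sympos.
Pure Math. 52. Amer. Math. Soc., 1991.

\bibitem{gs}
S.~Gupta and H.~Seshadri.
On domains biholomorphic to Teichm\"uller spaces.
\emph{Int. Math. Res. Not.}, 2020.

\bibitem{hubbard_koch}
J.~H. Hubbard and S.~Koch.
An analytic construction of the Deligne--Mumford compactification of the moduli
space of curves.
\emph{J. Differential Geom.}, 98:261--313, 2014.

\bibitem{imayoshi_shiga}
Y.~Imayoshi and H.~Shiga.
A finiteness theorem for holomorphic families of Riemann surfaces.
In \emph{Holomorphic functions and moduli, Vol.~II}. Springer, 1988.

\bibitem{lempert}
L.~Lempert.
Holomorphic retracts and intrinsic metrics in convex domains.
\emph{Anal. Math.}, 8:257--261, 1982.

\bibitem{lpw}
J.~Liu, X.~Pu, and L.~Wang.
Local convexity obstructions for bounded realizations of Teichm\"uller space.
Preprint, arXiv:2611.04653, 2026.

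\bibitem{markovic}
V.~Markovic.
Carath\'eodory's metrics on Teichm\"uller spaces and $L$-shaped pillowcases.
\emph{Duke Math. J.}, 167:497--535, 2018.

\bibitem{minsky}
Y.~N. Minsky.
Extremal length estimates and product regions in Teichm\"uller space.
\emph{Duke Math. J.}, 83:249--286, 1996.

\bibitem{royden}
H.~L. Royden.
Automorphisms and isometries of Teichm\"uller space.
In \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Studies 66.
Princeton Univ. Press, 1971.

\bibitem{shiga}
H.~Shiga.
On analytic and geometric properties of Teichm\"uller spaces.
\emph{J. Math. Kyoto Univ.}, 24:441--452, 1984.

\bibitem{siu}
Y.-T. Siu.
Uniformization in several complex variables.
In \emph{Contemporary geometry}. Plenum, 1991.

\bibitem{sullivan}
D.~Sullivan.
On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic
motions.
In \emph{Riemann surfaces and related topics}, Ann. of Math. Studies 97.
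Princeton Univ. Press, 1981.

\bibitem{tanigawa}
H.~Tanigawa.
Holomorphic mappings into Teichm\"uller spaces.
\emph{Proc. Amer. Math. Soc.}, 117, 1993.

\bibitem{walsh}
C.~Walsh.
The asymptotic geometry of the Teichm\"uller metric.
\emph{Geom. Dedicata}, 200, 2019. arXiv:1210.5565.

\bibitem{wolpert}
S.~Wolpert.
The length spectra as moduli for compact Riemann surfaces.
\emph{Ann. of Math. (2)}, 109:323--351, 1979.

\end{thebibliography}

\end{document}
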